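\documentclass{amsproc}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Motivic Zeta Functions, Crossed Products, and Jordan Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over every field there is a K3 surface whose motivic zeta
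function is irrational, even after the class $\LL$ of the affine line is
inverted. In fact it becomes transcendental under a field-valued motivic
measure which sends $\LL$ to $1$. This answers Kapranov's rationality
question in positive characteristic, in particular over finite fields,
and disproves the conjecture of Denef and Loeser over every field, in
particular over $\CC$. In characteristic zero the same conclusion holds
for every smooth projective variety whose even cohomology is not entirely
of Hodge type $(i,i)$. The proof uses an integral form of the
decomposition of the homology of $\CC[S_n]\ltimes A^{\otimes n}$ by cycle
types.
\end{abstract}

\maketitle

\section{Introduction}

In this note we prove that the motivic zeta function of a variety is in
general irrational, whatever the ground field, and that inverting the
class of the affine line does not make it rational.

Let $K_0(\Var_k)$ be the Grothendieck ring of varieties over a field $k$,
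and let $\LL=[\mathbb A^1]$. The motivic zeta function of a
quasiprojective variety $X$ is the generating series of its symmetric
powers,
$$
Z_X(t)=\sum_{n\ge0}[S^nX]\,t^n\in K_0(\Var_k)[[t]].
$$
By a motivic measure we mean a ring homomorphism $\mu$ from $K_0(\Var_k)$
to a field. If $k$ is finite and $\mu$ counts points, then $\mu(Z_X)$ is
the Hasse--Weil zeta function, which is rational by Dwork's theorem.
Kapranov \cite{Ka} proved a rationality theorem for curves and general
measures, and asked whether $\mu(Z_X)$ is always rational.

For $k=\CC$ Larsen and Lunts showed that it is not \cite{LL1}, and that a
surface has rational zeta function exactly when its Kodaira dimension is
$-\infty$ \cite{LL2}. V.~Shein has extended the irrationality statement to
higher dimensions. The measures of \cite{LL1,LL2} are built using weak
factorization, so they are available only in characteristic zero, and
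they send $\LL$ to $0$. Denef and Loeser
(\cite{DL}, Conjecture 7.5.1) conjectured that $Z_X$ is rational over
$K_0(\Var_k)[\LL^{-1}]$, the ring used in motivic integration. For $k=\QQ$
this was disproved in \cite{LL3}: there is a K3 surface $X$ such that
$P(t)Z_X(t)$ is not a polynomial for any polynomial $P$ over
$K_0(\Var_\QQ)[\LL^{-1}]$ with $P(0)=1$. As far as we know, the conjecture
remained open over $\CC$, no single measure with $\mu(\LL)\ne0$ and
$\mu(Z_X)$ irrational was known, and in positive characteristic the
question was open even without inverting $\LL$.

We construct a measure $\mu$ with $\mu(\LL)=1$ and $\mu(Z_X)$
transcendental in two situations. In the first, $k$ has characteristic
zero and $X$ is any smooth projective variety with
$H^j(X,\Omega^i)\ne0$ for some $i\ne j$ of the same parity (Theorem
\ref{zero}). In the second, $k$ has positive characteristic and $X$ is a
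surface with $b_1=0$ which lifts to characteristic zero and is not
supersingular (Theorem \ref{positive}). As a consequence, Kapranov's
question has a negative answer, and the Denef--Loeser conjecture fails,
over every field (Corollary \ref{all}).

Our starting point is the computation by Etingof and Oblomkov of the
Hochschild homology of $\CC[S_n]\ltimes A^{\otimes n}$ (\cite{EO},
Proposition 2.1 and Theorem 3.1). Its main point is that a cycle of length
$n$ contributes a single copy of the homology of $A$. So a class $x$ gives
rise to a class $p_n(x)$ which is linear in $x$. We work in topological
$K$-theory, where the same decomposition holds and there is also an
integral structure. There, for $n$ a power of a prime $\ell$, the linear
expression $p_n(x)$ is tied by congruences to the $n$-th power of $x$. As
a result, an automorphism which is trivial modulo $\ell$ for $n=1$ acquires
Jordan blocks of sizes $\ell^m+1$ as $n$ grows. Each new size gives a new
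choice in the construction of a measure. This produces uncountably many
zeta functions with algebraic coefficients, and only countably many of
them can be algebraic functions.

Several ingredients come from earlier work. Invariants of $K_0(\Var_k)$
made from integral cohomology, taken up to direct sums rather than exact
sequences, appear in \cite{GiS,Ek,Ef}. The idea of approaching the
Denef--Loeser conjecture through mod $\ell$ Galois representations and
Hilbert schemes is due to Larsen and Lunts \cite{LL3}. We also rely on the
comparison of motivic and categorical zeta functions in \cite{BGLL}, and
on the integral bases of \cite{QW,LQ}. The main new step is Theorem
\ref{key}.

\section{Lattices with an operator}

Throughout, $\ell$ is an odd prime. If $H$ is an abelian group or a
$\ZZ_\ell$-module, $\overline H$ denotes $H$ modulo torsion. The
\emph{split Grothendieck ring} of an additive tensor category is generated
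by the isomorphism classes of objects, with relations
$[M\oplus M']=[M]+[M']$.

\subsection{Transcendental series}

\begin{definition}
Let $A$ be a commutative ring. A series $f\in A[[t]]$ is \emph{somewhere
transcendental} if there is a homomorphism $\mu$ from $A$ to a field $F$ of
characteristic zero such that $\mu(f)$ is transcendental over $F(t)$.
\end{definition}

\begin{lemma}\label{extend}
Let $\phi:A\to A'$ be a ring homomorphism and $f\in A[[t]]$.

(i) If $\phi(f)$ is somewhere transcendental, then so is $f$.

(ii) If $\phi$ is injective, the converse holds.
\end{lemma}

\begin{proof}
Part (i) is clear. For $D\ge1$ consider the matrix with $(D+1)^2$ rows and
infinitely many columns formed by the coefficients of the series $t^if^j$,
$0\le i,j\le D$. Let $I_D\subset A$ be the ideal of its maximal minors. For
a homomorphism $\mu$ to a field, $\mu(f)$ is transcendental if and only if
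$\mathfrak p=\ker\mu$ contains none of the $I_D$.

Take such a $\mu$ with values in characteristic zero. If $\phi$ is
injective, the ring $A'\otimes_AA_{\mathfrak p}$ contains
$A_{\mathfrak p}$. So it is nonzero and maps to a field $F'$. The kernel
of $A\to F'$ lies in $\mathfrak p$. Hence it contains no $I_D$ and no
nonzero integer, and the homomorphism $A'\to F'$ is as required.
\end{proof}

\subsection{Jordan blocks}
Let $\G$ be the split Grothendieck ring of finite dimensional
$\FF_\ell$-vector spaces with a unipotent operator $g$, which acts on tensor
products by $g\otimes g$. The Jordan blocks $J_r$ of sizes $r\ge1$ form a
basis of $\G$; we put $J_0=0$. The blocks with $r\le\ell^m$ span a subring
$\G_m$, the Green ring of the cyclic group of order $\ell^m$. A
\emph{character} of one of these rings is a homomorphism to $\CC$. Since
$\G_m$ has finite rank, characters take algebraic values.

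\begin{proposition}\label{green} (Green, \cite{Gr})
The algebras $\G_m\otimes\CC$ are semisimple. If $q=\ell^m$ and
$w=J_{q+1}-J_{q-1}$, then
\begin{gather*}
wJ_r=J_{r+q}-J_{q-r},\qquad 1\le r\le q,\\
wJ_r=J_{r+q}+J_{r-q},\qquad q<r\le(\ell-1)q.
\end{gather*}
\end{proposition}

\begin{corollary}\label{tree}
Every character of $\G_m$ has exactly $\ell$ extensions to $\G_{m+1}$, and
these take distinct values on $J_{\ell^m+1}$. In particular, $\G$ has
uncountably many characters.
\end{corollary}

\begin{proof}
By the two formulas and induction on $r$, the elements
$1,w,\dots,w^{\ell-1}$ span $\G_{m+1}$ over $\G_m$. Comparing ranks over
$\ZZ$, we see that they form a basis. So the fiber of
$\G_{m+1}\otimes\CC$ over a character of $\G_m$ is an algebra of dimension
$\ell$ generated by $J_{\ell^m+1}$. As a quotient of a semisimple
commutative algebra, it is isomorphic to $\CC^\ell$.
\end{proof}

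\subsection{Fock lattices}

\begin{definition}
A \emph{lattice} is a free $\ZZ_\ell$-module $M$ of finite rank together
with a $\QQ_\ell$-linear operator $\xi$ on $M\otimes\QQ$. We do not require
$\xi$ to preserve $M$.
\end{definition}

Morphisms of lattices are $\ZZ_\ell$-linear maps which commute with $\xi$.
On a tensor product $\xi$ acts as $\xi\otimes1+1\otimes\xi$, and the unit
lattice is $\ZZ_\ell$ with $\xi=0$. Let $R$ be the split Grothendieck ring
of lattices. Idempotents split, and endomorphism rings are finite over
$\ZZ_\ell$. So the Krull--Schmidt theorem holds, and the indecomposable
lattices form a basis of $R$.

Let $L$ be a lattice. Consider the symmetric algebra over $\QQ_\ell$ of
$\bigoplus_{i\ge1}L\otimes\QQ$. Write $p_i(x)$ for the copy of $x$ in the
$i$-th summand, and give it weight $i$. Let $\xi$ act as the derivation
with $\xi p_i(x)=p_i(\xi x)$. Define elements $h_n(x)$ of weight $n$ by
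\begin{equation}\label{newton}
h(x)=\sum_{n\ge0}h_n(x)t^n=\exp\Bigl(\sum_{i\ge1}p_i(x)\frac{t^i}{i}\Bigr).
\end{equation}
Let $\Lambda(L)$ be the $\ZZ_\ell$-subalgebra generated by all $h_n(x)$,
$x\in L$. If $x_1,\dots,x_d$ is a basis of $L$ and $c_j\in\ZZ_\ell$, then
$h(\sum c_jx_j)=\prod h(x_j)^{c_j}$, and the binomial coefficients of the
$c_j$ lie in $\ZZ_\ell$. Therefore $\Lambda(L)$ is the polynomial ring over
$\ZZ_\ell$ in the $h_n(x_j)$, $n\ge1$. Each of its weight components is a
lattice.

\begin{theorem}\label{key}
Let $L$ be a lattice with $\xi\ne0$ and $\xi L\subset\ell L$. Let
$B=\bigoplus_{n\ge0}B_n$, where $B_0$ is the unit lattice and each $B_n$ is
a lattice with $\xi B_n\subset\ell B_n$. Let $M_n$ be the component of
weight $n$ in $\Lambda(L)\otimes B$, and define $Z\in1+tR[[t]]$ by
\begin{equation}\label{product}
\prod_{i\ge1}Z(t^i)=\sum_{n\ge0}[M_n]\,t^n.
\end{equation}
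Then $Z$ is somewhere transcendental.
\end{theorem}

\begin{proof}
1. Call a lattice $M$ \emph{small} if two conditions hold. First,
$\xi M'\subset\ell M'$ for some finitely generated $\ZZ_\ell$-submodule
$M'$ spanning $M\otimes\QQ$, so that $g=\exp\xi$ converges. Second,
$gM=M$. Direct sums, direct summands and tensor products of small lattices
are small. Hence their classes span a subring $R'\subset R$, with the
indecomposable small lattices as a basis.

If $M$ is small, then $g\equiv1$ modulo $\ell$ on $M'$. So the
characteristic polynomial of $g$ is a power of $T-1$ modulo $\ell$, and $g$
is unipotent on $M/\ell M$. We obtain a ring homomorphism
$$
\rho:R'\to\G,\qquad [M]\mapsto[M/\ell M,\,g].
$$

The lattices $M_n$ are small. For $M'$ take the span of the products of
monomials in the $p_i(x_j)$ with elements of $B$. The operator $g$ acts on
the symmetric algebra as the automorphism $p_i(x)\mapsto p_i(gx)$. So it
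sends $h_n(x)$ to $h_n(gx)$, and it preserves $\Lambda(L)$. It also
preserves $B$, and is trivial on $B/\ell B$ and on $L/\ell L$.

The coefficient of $t^n$ on the left of (\ref{product}) is the $n$-th
coefficient of $Z$ plus an integer polynomial in the previous ones. Thus
$Z$ is well defined and lies in $R'[[t]]$.

2. Let $a\ge1$ be the largest integer with $\xi L\subset\ell^aL$. Fix
$m\ge0$, and put $q=\ell^m$, $N=\ell^{a+m}$. We claim that
\begin{equation}\label{block}
\rho[M_N]\in b\,J_{q+1}+\G_m\quad\text{for some integer }b\ge1.
\end{equation}

On $L$ we have $g^q=\exp(q\xi)=1+N\eta$, where $\eta$ is an endomorphism of
$L$ congruent to $\ell^{-a}\xi$ modulo $\ell$. In particular, $\eta$ is
nonzero modulo $\ell$. Since $N$ is a power of $\ell$,
$$
g^qh(x)=h(x)\,h(\eta x)^N\equiv h(x)\bigl(1+h_1(\eta x)^Nt^N\bigr)
\pmod{\ell,\ t^{N+1}}.
$$
So modulo $\ell$ the operator $g^q$ fixes $h_n(x_j)$ for $n<N$, while
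$$
(g^q-1)h_N(x_j)=h_1(\eta x_j)^N.
$$
The space $M_N/\ell M_N$ is spanned by the $h_N(x_j)$ and by the products
of elements of $B$ with monomials in the $h_n(x_j)$, $n<N$. The latter are
fixed by $g^q$. Hence the image of $(g-1)^q=g^q-1$ is the span of the
elements $h_1(\eta x_j)^N$. Its dimension $b$ is positive, because
$\Lambda(L)/\ell\Lambda(L)$ is a polynomial ring and some $h_1(\eta x_j)$
is a nonzero linear form in it. This image is fixed by $g$, since $g$ is
trivial on $L/\ell L$.

Thus $(g-1)^q$ has rank $b$ and $(g-1)^{q+1}=0$. This means that $g$ has
exactly $b$ blocks of size $q+1$, and that all other blocks are smaller.
So (\ref{block}) holds.

3. Let $s\ne s'$ be characters of $\G$. They agree on $\G_0=\ZZ$, so there
is an $m$ such that they agree on $\G_m$ and not on $\G_{m+1}$. By
Corollary \ref{tree} and (\ref{block}), they take different values on
$\rho[M_N]$, $N=\ell^{a+m}$. By (\ref{product}), $s\rho(Z)\ne s'\rho(Z)$.

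So the series $s\rho(Z)$ form an uncountable subset of
$\overline\QQ[[t]]$. A series with coefficients in $\overline\QQ$ which is
algebraic over $\CC(t)$ is algebraic over $\overline\QQ(t)$, and there are
only countably many such series. Hence some $s\rho(Z)$ is transcendental.
It remains to apply Lemma \ref{extend}(ii) to $R'\subset R$.
\end{proof}

\section{$K$-theory of crossed products}\label{crossed}

Let $X$ be a smooth complex projective variety, and let
$K^*=K^0\oplus K^{-1}$ be complex topological $K$-theory. Put
$$
\F=\bigoplus_{n\ge0}\F_n,\qquad \F_n=\overline K{}^*_{S_n}(X^n).
$$
Thus $\F_n$ is the $K$-theory, modulo torsion, of the crossed product of
$S_n$ with the algebra of continuous functions on $X^n$. External product
followed by induction makes $\F$ a supercommutative ring.

For $x\in K^0(X)$ let $h_n(x)\in\F_n$ be the equivariant external power
$x^{\boxtimes n}$ of \cite{At}. We regard $K^{-1}(X)$ as the kernel of the
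restriction $K^0(\TT\times X)\to K^0(X)$, where $\TT$ is the circle. This
defines the Adams operations $\psi^n$ on $K^{-1}(X)$. For
$y\in K^{-1}(X)$ let $e_n(y)\in\F_n$, $n\ge1$, be the odd class obtained by
restricting $y^{\boxtimes n}$ to $\TT\times X^n$ along the diagonal of
$\TT^n$.

If $\sigma\in S_n$ has $r$ cycles, then $(X^n)^\sigma=X^r$. Let
$$
\tr_\sigma:\F_n\otimes\CC\to K^*(X^r)\otimes\CC
$$
be the map which restricts a class to $X^r$, splits it into eigenclasses
of $\sigma$, and adds these with the eigenvalues as coefficients.

\begin{proposition}\label{fock}
Let $x_1,\dots,x_d$ and $y_1,\dots,y_{d'}$ be bases of
$\overline K{}^0(X)$ and $\overline K{}^{-1}(X)$.

(i) $\F$ is the tensor product of the polynomial ring over $\ZZ$ in the
$h_n(x_j)$ and the exterior algebra over $\ZZ$ in the $e_n(y_j)$, $n\ge1$.

(ii) The classes $p_n(x)$ defined by (\ref{newton}) are linear in $x$, and
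the classes $e_n(y)$ are linear in $y$.

(iii) Let $\xi$ be an operator on $K^*(X)\otimes\QQ=H^*(X,\QQ)$ preserving
the cohomological degree, extended to all $X^r$ by the Leibniz rule. Then
the derivation of $\F\otimes\QQ$ given by
$$
p_n(x)\mapsto p_n(\xi x),\qquad e_n(y)\mapsto e_n(\xi y)
$$
is, on each $\F_n\otimes\QQ$, the only operator which all the maps
$\tr_\sigma$ intertwine with $\xi$.
\end{proposition}

\begin{remark*}
The description of $\F\otimes\CC$ is due to Segal and Wang \cite{Se,Wa}. It
is the topological counterpart of \cite{EO}, Theorem 3.1. The integral
statement may be known to experts. We obtain it by the duality argument
which Qin and Wang \cite{QW} used for Hilbert schemes.
\end{remark*}

\begin{proof}
1. By \cite{AS2}, the maps $\tr_\sigma$ identify $\F_n\otimes\CC$ with the
sum, over conjugacy classes, of the invariants of the centralizer of
$\sigma$ in $K^*(X^r)\otimes\CC$. Each cycle of $\sigma$ acts trivially on
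$X^r$, so the centralizer acts only by permuting cycles of equal length. By
the formula for induced characters, $\tr_\sigma(uv)$ is the sum of
$\tr_{\sigma'}u\boxtimes\tr_{\sigma''}v$ over all ways to divide the cycles
of $\sigma$ into two sets $\sigma',\sigma''$ of the appropriate total
lengths. It follows that $\F\otimes\CC$ is the free supercommutative
algebra on the classes whose traces vanish outside the $n$-cycles, $n\ge1$.
For each $n$ these classes form one copy of $K^*(X)\otimes\CC$.

If $\sigma$ has cycles of lengths $i_1,\dots,i_r$, then by \cite{At}
$$
\tr_\sigma(x^{\boxtimes n})=\psi^{i_1}x\boxtimes\dots\boxtimes\psi^{i_r}x.
$$
Comparing with the product formula, we see that $p_n(x)$ has trace
$n\psi^nx$ on an $n$-cycle and zero on other permutations. Apply the same
formula to $y\in K^0(\TT\times X)$, and restrict to the diagonal circle.
The Chern character of each factor is divisible by the generator of
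$H^1(\TT)$, so the product vanishes for $r\ge2$. Hence $e_n(y)$ has trace
$\psi^ny$ on an $n$-cycle and zero on other permutations.

The operation $\psi^n$ acts by $n^j$ on $H^{2j}$ and $H^{2j-1}$. So it is
rationally invertible and commutes with $\xi$. This proves (ii), (iii), and
the rational version of (i). It also shows that $h_n(x)$ and $e_n(y)$
depend only on $x$ and $y$ modulo torsion.

2. Let $\chi:K^*(X)\to\ZZ$ be the index defined by the complex structure,
extended by zero on odd classes. By Poincar\'e duality in $K$-theory, the
form $\chi(zz')$ is unimodular on $\overline K{}^*(X)$. For $u,v\in\F_n$
let $\langle u,v\rangle\in\ZZ$ be the multiplicity of the trivial
representation in the equivariant index of the product of $u$ and $v$ in
the ring $\overline K{}^*_{S_n}(X^n)$.

By the Lefschetz formula \cite{AS1}, the trace of $\sigma$ on the index of
a class $u$ equals
$(\tau_{i_1}\otimes\dots\otimes\tau_{i_r})(\tr_\sigma u)$, where $\tau_i$
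is an even linear functional on $K^*(X)\otimes\CC$ depending only on $i$.
To find $\tau_n$, take $u=E^{\boxtimes n}$ for a vector bundle $E$. Its
index is the $n$-th tensor power of a superspace of superdimension
$\chi(E)$. The supertrace of an $n$-cycle on this power is again
$\chi(E)$. Therefore
$$
\tau_n(\psi^nz)=\chi(z),\qquad z\in K^0(X).
$$
The $n$-cycles make up the fraction $1/n$ of $S_n$, and
$\psi^ny\cdot\psi^ny'=n\psi^n(yy')$ for odd $y,y'$. So
$$
\langle p_n(x),p_n(x')\rangle=n\chi(xx'),\qquad
\langle e_n(y),e_n(y')\rangle=\chi(yy').
$$
By the product formula of step 1, the pairing of two monomials in these
generators is the sum, over all weight-preserving matchings of their
factors, of the products of the pairings of the factors, with the usual
signs.

3. Let $x_j^*$, $y_j^*$ be the bases dual to $x_j$, $y_j$. For a partition
$\lambda$ let $h_\lambda(x)$ and $m_\lambda(x)$ be the complete and monomial
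symmetric functions evaluated at the power sums $p_i(x)$. Both are integer
polynomials in the $h_n(x)$, so they lie in $\F$. The functions $h_\lambda$
and $m_\lambda$ are dual for the Hall pairing. So by step 2 the elements
$$
\prod_jh_{\lambda^j}(x_j)\prod_{(n,j)\in I}e_n(y_j)
\qquad\text{and}\qquad
\prod_jm_{\lambda^j}(x_j^*)\prod_{(n,j)\in I}e_n(y_j^*),
$$
where $I$ runs over finite sets of pairs, form two bases of $\F\otimes\QQ$
which are dual up to sign. Both lie in $\F$, where the pairing is
integral. Hence every element of $\F$ has integer coordinates in the first
basis. This proves (i).
\end{proof}

\section{Zeta functions in characteristic zero}

\subsection{Derivations of cohomology}
Let $k$ be algebraically closed, of characteristic different from $\ell$.
Fix a generator of $\ZZ_\ell(1)$, so that algebraic correspondences of all
degrees act on $\ell$-adic cohomology.

\begin{definition}
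A \emph{derivation of cohomology} is a family of degree-preserving
operators $\xi_Y$ on $H^*(Y,\QQ_\ell)$, one for each smooth projective
variety $Y$ over $k$, which commute with all algebraic correspondences and
satisfy $\xi_{Y\times Y'}=\xi_Y\otimes1+1\otimes\xi_{Y'}$.
\end{definition}

Such a family vanishes for a point, so it kills all algebraic classes.

\begin{lemma}\label{derivation}
Let $X$ be smooth and projective over $k$.

(i) Let $k=\CC$, and suppose that $H^{2i}(X)$ is not of type $(i,i)$. Then
there is a derivation of cohomology, defined on rational Betti cohomology,
which is nonzero on $H^{2i}(X)$.

(ii) Suppose that the absolute Galois group of a finitely generated field
of definition of $X$ has infinite image in $GL(H^{2i}(X,\QQ_\ell(i)))$.
Then there is a derivation of cohomology which is nonzero on $H^{2i}(X)$.
\end{lemma}

\begin{proof}
For a finite set $\Sigma$ of smooth projective varieties we define a Lie
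algebra $\mathfrak g_\Sigma$ of operators on
$\bigoplus_{Y\in\Sigma}H^*(Y)$.

In case (i), let it be the Lie algebra of the Hodge group. This is the
smallest algebraic group over $\QQ$ whose real points contain the circle
acting on $H^{a,b}$ by $z^{a-b}$.

In case (ii), choose a finitely generated field $k_0\subset k$ over which
all $Y\in\Sigma$ are defined and which contains the $\ell$-th roots of
unity. Its cyclotomic character $\omega$ has values in $1+\ell\ZZ_\ell$, and
so has a unique square root with values in this group. Let
$\mathfrak g_\Sigma$ be the Lie algebra of the image of the Galois group of
$k_0$ acting on $\bigoplus_{Y,j}H^j(Y,\QQ_\ell)\otimes\omega^{j/2}$.
Enlarging $k_0$ replaces the image by an open subgroup, so
$\mathfrak g_\Sigma$ does not depend on the choices.

In both cases $\mathfrak g_\Sigma$ commutes with the correspondences between
members of $\Sigma$. It satisfies the Leibniz rule if
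$Y,Y',Y\times Y'\in\Sigma$. By assumption, $\mathfrak g_{\{X\}}$ acts
nontrivially on $H^{2i}(X)$. For $\Sigma\subset\Sigma'$ the restriction
$\mathfrak g_{\Sigma'}\to\mathfrak g_\Sigma$ is onto. The inverse limit of
these finite dimensional spaces is dual to the union of their duals, so it
maps onto $\mathfrak g_{\{X\}}$. Every element of the limit is a derivation
of cohomology, and the lemma follows.
\end{proof}

\subsection{The zeta function}
Call a dg category over $\CC$ \emph{geometric} if it is equivalent to an
admissible subcategory of $D^b(Y)$ for some smooth projective $Y$. Let
$\Gamma$ be the abelian group generated by geometric categories, with a
relation $[\mathcal C]=[\mathcal A]+[\mathcal B]$ for each semiorthogonal
decomposition $\mathcal C=\langle\mathcal A,\mathcal B\rangle$. The rule
$Y\mapsto[D^b(Y)]$ extends to an additive map
$c:K_0(\Var_\CC)\to\Gamma$ \cite{BLL}. For smooth projective $X$ the
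equivariant category $D^b_{S_n}(X^n)$ is geometric \cite{BLS}. The
following formula was conjectured by Galkin and Shinder \cite{GS}, who
checked it in dimensions at most two.

\begin{proposition}\label{bgll}
(Bergh, Gorchinskiy, Larsen, Lunts, \cite{BGLL})
For every smooth complex projective variety $X$ we have, in $\Gamma[[t]]$,
$$
\sum_{n\ge0}[D^b_{S_n}(X^n)]\,t^n=c\Bigl(\prod_{i\ge1}Z_X(t^i)\Bigr).
$$
\end{proposition}

\begin{theorem}\label{zero}
Let $X$ be a smooth projective variety over a field $k$ of characteristic
zero. Suppose that $H^j(X,\Omega^i)\ne0$ for some $i\ne j$ with $i+j$ even.
Then there are a field $F$ of characteristic zero and a motivic measure
$\mu:K_0(\Var_k)\to F$ such that $\mu(\LL)=1$ and $\mu(Z_X)$ is
transcendental over $F(t)$.
\end{theorem}

\begin{proof}
We must show that $Z_X$ is somewhere transcendental over the ring
$A_k=K_0(\Var_k)/(\LL-1)$.

1. We may assume that $k=\CC$. Indeed, $X_{\bar k}$ comes from a countable
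algebraically closed subfield $k_0\subset\bar k$, which embeds in $\CC$.
The map $A_{k_0}\to A_{\bar k}$ is injective: a relation over $\bar k$ is
defined over a finitely generated $k_0$-algebra, and can be specialized to
a $k_0$-point of it. So Lemma \ref{extend} carries the statement from
$\CC$ to $k_0$, then to $\bar k$, and then to $k$.

2. Choose $\xi$ as in Lemma \ref{derivation}(i), and transport it to
$K^*(Y)\otimes\QQ$ by the Chern character. Multiplying it by a power of
$\ell$, we may assume that it maps $\overline K{}^*(X)\otimes\ZZ_\ell$ into
$\ell$ times itself. It is nonzero on
$L=\overline K{}^0(X)\otimes\ZZ_\ell$.

We use Blanc's topological $K$-theory $K^*(\mathcal C)$ of dg categories
\cite{Bl}. It is functorial and takes semiorthogonal decompositions to
direct sums. For a finite group $G$ acting on a smooth projective $Y$ we
have $K^*(D^b_G(Y))=K_G^*(Y)$, compatibly with pullbacks, pushforwards and
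tensoring by perfect complexes \cite{Bl,HP}.

A dg functor $D^b(Y)\to D^b(Y')$ is given by a kernel. By the
Riemann--Roch theorem it acts on rational $K$-theory through an algebraic
correspondence, so it commutes with $\xi$. If $\mathcal C\subset D^b(Y)$
is admissible, then $K^*(\mathcal C)$ is the summand of $K^*(Y)$ cut out by
the projection functor. So $\xi$ restricts to $K^*(\mathcal C)\otimes\QQ$.
Composing with projections and inclusions, we see that $\xi$ commutes with
all dg functors between geometric categories. In particular, it does not
depend on the embedding. (Hodge structures on geometric categories are
defined in the same way in \cite{Pe}.) We obtain an additive map
$$
\kappa:\Gamma\to R,\qquad
[\mathcal C]\mapsto[\overline K{}^*(\mathcal C)\otimes\ZZ_\ell,\ \xi].
$$

3. The composition $\nu=\kappa c$ is a ring homomorphism. It is enough to
check this on smooth projective $Y,Y'$, since their classes span
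$K_0(\Var_\CC)$. The external product embeds
$\overline K{}^*(Y)\otimes\overline K{}^*(Y')$ in
$\overline K{}^*(Y\times Y')$ with finite index, compatibly with $\xi$. The
index pairing is integral on the larger group and unimodular on the
smaller one, so the two coincide. Also $\nu(\mathbb P^1)=2$, so
$\nu(\LL)=1$.

4. The eigenclasses in the definition of $\tr_\sigma$ are induced by dg
functors $D^b_{S_n}(X^n)\to D^b(X^r)$. So $\tr_\sigma$ commutes with $\xi$,
and $\xi$ acts on $\F\otimes\QQ$ as in Proposition \ref{fock}(iii). By
parts (i) and (ii) of that proposition,
$$
\F\otimes\ZZ_\ell=\Lambda(L)\otimes B,
$$
where $B$ is the exterior algebra on copies of the lattice
$\overline K{}^{-1}(X)\otimes\ZZ_\ell$, one in each positive weight. The
pair $L,B$ satisfies the assumptions of Theorem \ref{key}. Applying $\kappa$
to Proposition \ref{bgll}, we find that $\nu(Z_X)$ satisfies
(\ref{product}). So it is somewhere transcendental, and the theorem follows
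from Lemma \ref{extend}(i).
\end{proof}

\section{Zeta functions in positive characteristic}

Let $k$ be a field of characteristic $p>0$, and let $X$ be a smooth
projective geometrically connected surface over $k$. We say that $X$
\emph{lifts} if $X_{\bar k}$ is the special fiber of a smooth projective
scheme over a discrete valuation ring of characteristic zero. We say that
$X$ is \emph{not supersingular} if, for some odd prime $\ell\ne p$, the
absolute Galois group of a finitely generated field of definition has
infinite image in $GL(H^2(X_{\bar k},\QQ_\ell(1)))$. For $X$ defined over
$\FF_q$ this holds as soon as some eigenvalue of Frobenius on $H^2$ is not
$q$ times a root of unity.

\begin{theorem}\label{positive}
Suppose that $b_1(X)=0$, that $X$ lifts, and that $X$ is not supersingular.
Then there are a field $F$ of characteristic zero and a motivic measure
$\mu:K_0(\Var_k)\to F$ such that $\mu(\LL)=1$ and $\mu(Z_X)$ is
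transcendental over $F(t)$.
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed. The role of the crossed
products will be played by the Hilbert schemes $X^{[n]}$, which are smooth
and projective. By Lemma \ref{derivation}(ii) there is a derivation of
cohomology $\xi$ which is nonzero on $L=\overline H{}^2(X,\ZZ_\ell)$. After
rescaling, $\xi L\subset\ell L$.

1. Consider Voevodsky's motives over $k$ with coefficients in $\ZZ[1/p]$.
The following facts are known without resolution of singularities. Every
variety $Y$ has a motive with compact supports $M^c(Y)$, which is a
geometric motive and is the usual motive if $Y$ is smooth and projective.
It satisfies the localization triangle and the K\"unneth formula, and is
invariant under universal homeomorphisms \cite{Ke,CD}. Moreover, the split
Grothendieck ring of Chow motives maps isomorphically to the Grothendieck
ring of the triangulated category of geometric motives \cite{Bo}.

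The rule $Y\mapsto(\overline H{}^*(Y,\ZZ_\ell),\xi)$ is compatible with
correspondences, so it defines an additive functor from Chow motives to
lattices. It preserves tensor products, since the K\"unneth sequence splits
and its Tor term is torsion. Composing, we get a ring homomorphism
$$
\nu:K_0(\Var_k)\to R
$$
with $\nu(Y)=[\overline H{}^*(Y,\ZZ_\ell),\xi]$ for smooth projective $Y$.
In particular, $\nu(\LL)=1$.

If a morphism $Y\to Y'$ is bijective on points with values in every
algebraically closed field, then it is a universal homeomorphism over each
stratum of some stratification of $Y'$. So in this case $\nu(Y)=\nu(Y')$.

2. We claim that
\begin{equation}\label{goettsche}
\sum_{n\ge0}\nu(X^{[n]})\,t^n=\prod_{i\ge1}\nu(Z_X)(t^i).
\end{equation}
This is G\"ottsche's formula \cite{Go}. We recall the argument, to make
clear that it applies in characteristic $p$.

Let $V=(V_i)_{i\ge1}$ be a sequence of quasiprojective varieties over $X$.
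For a sequence $(a_i)$ with $\sum ia_i=n$, take the open subset of
$\prod V_i^{a_i}$ where all the images in $X$ are distinct, and divide it by
the free action of $\prod S_{a_i}$. Let $C_n(V)$ be the disjoint union of
these quotients. Its class does not change if the $V_i$ are cut into
locally closed pieces.

Let $H_i$ be the variety of pairs consisting of a point of $X$ and a
subscheme of length $i$ supported there. Taking unions of subschemes gives a
morphism $C_n(H)\to X^{[n]}$ which is bijective on geometric points. A
choice of \'etale coordinates shows that $H_i\to X$ is Zariski locally
trivial. Its fiber has a decomposition into affine spaces
$\mathbb A^{d_\lambda}$, indexed by the partitions $\lambda$ of $i$
\cite{ES}. Thus $\nu(X^{[n]})=\nu(C_n(V))$ for
$V_i=\bigsqcup_{\lambda\vdash i}X\times\mathbb A^{d_\lambda}$.

Put $V_i'=\bigsqcup_{\lambda\vdash i}X$. By descent, $C_n(V)$ is a vector
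bundle over each component of $C_n(V')$. Since $\nu(\LL)=1$, we get
$\nu(C_n(V))=\nu(C_n(V'))$. A geometric point of $C_n(V')$ is a finite
subset of $X$ labeled by nonempty partitions of total size $n$. Recording,
for each $i$, the number of parts equal to $i$ at each point gives a
morphism
$$
C_n(V')\to\bigsqcup_{\sum ia_i=n}\ \prod_iS^{a_i}X,
$$
which is again bijective on geometric points. This proves
(\ref{goettsche}).

3. Choose a lift of $X$. Its relative Hilbert schemes are smooth and
projective. Its generic fiber descends to a field which embeds in $\CC$, and
so gives a complex surface $X'$ with $b_1=0$. By smooth and proper base
change, we may identify the $\ZZ_\ell$-cohomology of $X$, of $X^{[n]}$ and of
their products with that of the corresponding complex varieties.

By the theorem of Nakajima and Grojnowski \cite{Na,Gro},
$\bigoplus_nH^*(X'^{[n]},\QQ)$ is the symmetric algebra on classes
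$p_i(z)$ of weight $i\ge1$, which are linear in $z\in H^*(X',\QQ)$. The map
$z\otimes u\mapsto p_i(z)u$ is given by an algebraic correspondence from
$X'\times X'^{[n]}$ to $X'^{[n+i]}$, defined on the generic fiber of the
lift. Specializing this cycle, we see that the same map is given by an
algebraic correspondence over $k$. Hence $\xi$ acts on the symmetric
algebra as the derivation $p_i(z)\mapsto p_i(\xi z)$.

We now use the theorem of Li and Qin \cite{LQ}, which extends \cite{QW}. For
a smooth complex projective surface $X'$ with vanishing odd Betti numbers,
and a basis $x_1,\dots,x_d$ of $\overline H{}^2(X',\ZZ)$, it states that
the classes
$$
z_\lambda^{-1}\,p_\lambda(1)\,p_{\lambda'}(\mathrm{pt})\,
m_{\lambda^1}(x_1)\cdots m_{\lambda^d}(x_d)
$$
form a basis of $\bigoplus_n\overline H{}^*(X'^{[n]},\ZZ)$. Here
$\lambda,\lambda',\lambda^j$ are arbitrary partitions, $z_\lambda$ is the
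order of the centralizer of a permutation of type $\lambda$,
$p_\lambda=\prod p_{\lambda_i}$, and $m_\lambda(x)$ has the same meaning as
in Section \ref{crossed}.

The $m_\lambda$ form a basis of the ring of symmetric functions over $\ZZ$.
Therefore
$$
\bigoplus_n\overline H{}^*(X^{[n]},\ZZ_\ell)=\Lambda(L)\otimes B,
$$
where $B$ is spanned by the classes
$z_\lambda^{-1}p_\lambda(1)p_{\lambda'}(\mathrm{pt})$. Since $1$ and
$\mathrm{pt}$ are algebraic, $\xi=0$ on $B$. By (\ref{goettsche}) and
Theorem \ref{key}, the series $\nu(Z_X)$ is somewhere transcendental, as
required.
\end{proof}

\section{Examples}

\begin{corollary}\label{all}
Let $k$ be any field. There are a K3 surface $X$ defined over the prime
field of $k$, and a motivic measure $\mu$ on $K_0(\Var_k)$ with
$\mu(\LL)=1$, such that $\mu(Z_X)$ is transcendental. In particular, $Z_X$
is rational neither over $K_0(\Var_k)$ nor over $K_0(\Var_k)[\LL^{-1}]$.
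\end{corollary}

\begin{proof}
In characteristic zero, Theorem \ref{zero} applies to every K3 surface.

In characteristic $p$, choose an ordinary elliptic curve $E$ over $\FF_p$.
Let $X$ be the minimal resolution of $(E\times E)/\pm1$. It is a K3 surface;
for $p=2$ see \cite{Sh}. So $b_1(X)=0$, and $X$ lifts by \cite{De}. The
space $H^2(X)$ contains $H^2(E\times E)$, on which Frobenius has the
eigenvalue $\alpha^2$, where $\alpha$ is an eigenvalue on $H^1(E)$. As $E$
is ordinary, $\alpha$ is a unit at some prime above $p$, and $\alpha^2/p$ is
not a root of unity. So Theorem \ref{positive} applies.
\end{proof}

Here are some other varieties covered by Theorem \ref{zero}.

1. Every surface with $p_g>0$. Thus for these surfaces the irrationality
theorem of \cite{LL2} survives the inversion of $\LL$.

2. Every abelian variety of dimension at least two, and every product of
two curves of positive genus.

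3. Every smooth cubic fourfold, since it has $h^{3,1}=1$, and the blowup of
$\mathbb P^4$ along a K3 surface of degree six. The latter variety is
rational, so measures which send $\LL$ to $0$ cannot distinguish its class
from that of a point \cite{LL1}.

\begin{remarks}
1. The use of integral coefficients is essential. A Kummer surface has a
finite dimensional motive in the sense of Kimura \cite{Ki}, so its zeta
function is rational over the Grothendieck ring of Chow motives with
coefficients in $\QQ$. For the Kummer surfaces above, the proof of Theorem
\ref{positive} shows that this fails with coefficients in $\ZZ[1/p]$.

2. The measure $\mu$ comes from a counting argument and is not explicit. On
the other hand, the proof of Theorem \ref{key} shows that all but countably
many characters of $\G$ may be used to construct it.

3. Odd cohomology enters only through the factor $B$, and produces no large
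Jordan blocks. This agrees with Kapranov's theorem for curves. For the same
reason, our theorems say nothing about varieties whose even cohomology is
entirely of type $(i,i)$, such as quintic threefolds or surfaces with
$p_g=0$. It would be interesting to know whether the criterion of
\cite{LL2} holds over $K_0(\Var_\CC)[\LL^{-1}]$ for all surfaces.

4. In Theorem \ref{positive}, the assumptions that $X$ lifts and $b_1(X)=0$
are used only to describe the integral cohomology of $X^{[n]}$. We expect
that they can be dropped, but we have not proved this.
\end{remarks}

\end{document}
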